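\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Bb}{\overline B}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathscr R}
\newcommand{\Sph}{\mathbb S}
\DeclareMathOperator{\diverge}{div}

\title[Dynamic Monge--Kantorovich equations]{Global well-posedness of the dynamic Monge--Kantorovich equations near regular transport densities}
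\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q22, 35B35, 35B40, 35J70}
\keywords{Optimal transport; Transport density; Physarum dynamics; Global well-posedness; Regularity.}

\begin{document}

\begin{abstract}
The dynamic Monge--Kantorovich equations are a continuum model of a slime mold, and their solutions are conjectured to converge to the optimal transport density for the distance cost. We study the zero-flux problem in a smooth uniformly convex domain of any dimension. We prove the conjecture, in the $C^\infty$ topology, near every smooth transport density that has a smooth potential and vanishes exactly to first order on the boundary. Both the initial density and the source may be perturbed. The solution is global and smooth, and it converges faster than any power of time. It follows that the transport density and the monotone optimal map in Monge's problem are smooth up to the boundary for a nonempty open set of smooth data. The proof uses a two-tier energy method in a Sobolev scale built from orthogonal polynomials on the ball.
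\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation}

The slime mold \emph{Physarum polycephalum} finds short routes by thickening the tubes that carry a large flux and letting the others wither. On a graph this mechanism was modelled in \cite{TKN}, and the model is known to solve the shortest path problem \cite{BMV}. Its continuum version, introduced by Facca, Cardin and Putti \cite{FCP}, is the dynamic Monge--Kantorovich system
\begin{equation}\label{dmk}
\begin{cases}
-\diverge(\mu\nabla u)=f&\text{in }\Omega\\
\dt\mu=\mu(|\nabla u|-1)&\text{in }\Omega\\
\mu\,\p_\nu u=0&\text{on }\p\Omega\\
\mu\mid_{t=0}=\mu_0.
\end{cases}
\end{equation}
Here $\Omega\subset\mathbb R^d$ is bounded and convex, $\mu(t,x)>0$ is the conductivity, $u(t,x)$ is the potential, and $f(x)$ is a given source with mean zero. We normalize $\int_\Omega u=0$ and read the first and third equations as
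\begin{equation}\label{weak}
\int_\Omega\mu\nabla u\cdot\nabla\psi=\int_\Omega f\psi\quad\text{for all }\psi\in C^\infty(\Ob).
\end{equation}
It was conjectured in \cite{FCP} that, as $t\to\infty$, the solution tends to the solution of the Monge--Kantorovich equations
\begin{equation}\label{mk}
-\diverge(\mu\nabla u)=f,\qquad|\nabla u|\le1,\qquad|\nabla u|=1\ \text{ where }\mu>0.
\end{equation}
These describe the optimal transport of $f^+$ to $f^-$ for the cost $|x-y|$: $\mu$ is the transport density and $u$ is a Kantorovich potential \cite{EG,A,FM}.

The system \eqref{dmk} has no smoothing effect, no a priori bound for $|\nabla u|$ is available, and the linearization need not have a spectral gap. Short-time existence in H\"older spaces was proved in \cite{FCP} for $\mu_0$ bounded away from zero. A Lyapunov functional whose unique minimizer is the transport density was found in \cite{FDCP}, together with extensive numerical support for the conjecture. Both papers leave global existence and convergence open. Gradient flows of such functionals with respect to other metrics have been constructed by variational methods \cite{FP,HMZ}. They are different evolutions, and those constructions do not provide classical solutions of \eqref{dmk}.

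The regularity of the expected limit is itself a well-known problem. The transport density is bounded when $f$ is bounded \cite{DP}, and the monotone optimal map is continuous in the plane for continuous positive densities on disjoint convex sets \cite{FGP}. On the other hand, Li, Santambrogio and Wang \cite{LSW} found smooth positive densities on a convex domain whose monotone optimal map is not Lipschitz. Further counterexamples were given for the map in \cite{CI} and for the transport density in \cite{D}, and \cite{CI} asks for conditions on the data that guarantee a continuous optimal map.

In this paper we prove that \eqref{dmk} has global smooth solutions, converging in $C^\infty$ to the solution of \eqref{mk}, for an open set of data $(f,\mu_0)$. This set surrounds every steady state that is regular in the sense defined below. To our knowledge, no open set of data with global classical solutions was previously known for $d\ge2$. We do not assume any regularity of the solution of \eqref{mk} for the perturbed source; it is obtained from the flow.

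\subsection{Steady states}

From now on $d\ge2$ and $\Omega$ is smooth and uniformly convex. We fix a function $\phi\in C^\infty(\Ob)$ with
\[
\phi=0\text{ on }\p\Omega,\qquad\nabla^2\phi<0\text{ on }\Ob,\qquad\max\phi=1.
\]
It is comparable to the distance to $\p\Omega$.

\begin{definition}
A source $f$ is \emph{regular} if $f=-\diverge(\phi m_f\nabla u_f)$ for some $m_f,u_f\in C^\infty(\Ob)$ with $m_f>0$ and $|\nabla u_f|=1$ on $\Ob$, and $\int_\Omega u_f=0$.
\end{definition}

Then $(\phi m_f,u_f)$ solves \eqref{mk} and is a steady state of \eqref{dmk}. Every such domain has many regular sources. For instance, $u_f$ may be a linear function or, up to a constant, the distance to a smooth convex body disjoint from $\Ob$, and $m_f$ may be any smooth positive function.

The integral curves of $\nabla u_f$, called transport rays, are chords of $\Omega$. The pair $(m_f,u_f)$ is determined by $f$. Indeed, if $(m',u')$ is another one, then
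\[
\int_\Omega\phi m'=\int_\Omega fu'=\int_\Omega\phi m_f\nabla u_f\cdot\nabla u'\le\int_\Omega\phi m_f,
\]
and by symmetry equality holds. Hence $u'=u_f$, and integration along the rays gives $m'=m_f$.

The rays shrink to points where they become tangent to $\p\Omega$. They can nevertheless be straightened up to the boundary. Let $B$ be the open unit ball of $\mathbb R^d$.

\begin{lemma}\label{straight}
Let $4\le k\le\infty$, and let $u\in C^{k+1}(\Ob)$ satisfy $|\nabla u|=1$. There is a $C^{k-3}$ diffeomorphism $\Phi:\Bb\to\Ob$ such that $\p_d\Phi=c\,(\nabla u)\circ\Phi$ for a positive function $c$.
\end{lemma}

We say that $\Phi$ \emph{straightens} $u$. The proof is given in Appendix \ref{appB}.

\subsection{Reformulation}

By a \emph{smooth solution} of \eqref{dmk} we mean a pair $(\mu,u)=(\phi m,u)$ in which $m$ and $u$ are smooth up to the boundary and $m>0$ on $\Ob$. We transfer such solutions to the ball. Set
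\[
\omega=1-|x|^2,\qquad\ip{g}{h}=\int_B\omega\,g\cdot h\,dx.
\]
Let $\RR$ be the closure of $\{\nabla\psi:\psi\in C^\infty(\Bb)\}$ for this inner product, and let $\Pi$ be the orthogonal projection onto $\RR$.

A \emph{chart} is any smooth diffeomorphism $\Phi:\Bb\to\Ob$. Given a chart, put $J=|\det D\Phi|$ and $G=(D\Phi^TD\Phi)^{-1}$, and define $\sigma,U,A,\theta$ by
\begin{equation}\label{unknowns}
\omega e^\sigma=(\mu\circ\Phi)J,\qquad U=\nabla(u\circ\Phi),\qquad A=e^\sigma G,\qquad\theta=|\nabla u|\circ\Phi-1.
\end{equation}
The function $\sigma$ is smooth on $\Bb$ because $(\phi\circ\Phi)/\omega$ is smooth and positive. Let $F\in\RR$ be the field with $\ip{F}{\nabla\psi}=\int_B(f\circ\Phi)J\psi$ for all smooth $\psi$; see Lemma \ref{proj}. Then \eqref{dmk} becomes
\begin{equation}\label{sys}
\dt\sigma=\theta=(U\cdot GU)^{1/2}-1,\qquad\Pi(AU)=F,\qquad U\in\RR.
\end{equation}

As the limit of $\sigma$ is not known in advance, we estimate its time derivative instead. Suppose that $U$ does not vanish. Choose a smooth, positive, time-independent function $a$ on $\Bb$ and set
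\begin{equation}\label{wpb}
w=a\theta,\qquad X=\dt U,\qquad p=\frac{AU}{a},\qquad b=\frac{a^2e^{-\sigma}}{1+\theta}.
\end{equation}
We have $\dt A=\theta A$ and $\dt\theta=GU\cdot X/(1+\theta)$. Differentiating \eqref{sys} in time therefore gives
\begin{equation}\label{lin}
\dt w=b\,p\cdot X,\qquad\Pi(AX+wp)=0,\qquad X\in\RR.
\end{equation}
If $\Phi$ straightens $u$, then $GU=D\Phi^{-1}(\nabla u)\circ\Phi$ is a positive multiple of the last basis vector $e_d$. So at a regular steady state we can choose $\Phi$ and $a$ such that $p=e_d$. The coefficients $A$ and $b$ are in general far from constant.

\section{Main results}

We first fix the function spaces. Let $\Sph$ be the unit sphere of $\mathbb R^d\times\mathbb R^4$. We regard a function of $x\in\Bb$ as a function of $(x,y)\in\Sph$ that does not depend on $y$. The surface measure of $\Sph$, suitably normalized, projects to $\omega\,dx$. On such functions the operator $\Lambda^2=1-\Delta_{\Sph}$ takes the form
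\begin{equation}\label{Lambda}
\Lambda^2=1-\Delta+x_ix_j\p_i\p_j+(d+3)\,x\cdot\nabla.
\end{equation}
We write $\norm h_s^2=\ip{\Lambda^sh}{\Lambda^sh}$ and denote by $\HH^s$ the corresponding closed subspace of $H^s(\Sph)$. Vectors and matrices are treated componentwise. We fix an even integer $r$ and set $N$ by
\begin{equation}\label{rN}
r>\frac{d+3}2+14,\qquad N=r+16.
\end{equation}
By \eqref{embed}, $\HH^r\subset C^7(\Bb)$. The space of data is
\[
\mathcal X=\Big\{(f,m_0)\in C^\infty(\Ob)^2:\ \int_\Omega f=0,\ m_0>0\text{ on }\Ob\Big\},\qquad\mu_0=\phi m_0.
\]

\begin{theorem}\label{main}
Let $f_*$ be a regular source, and write $(m_*,u_*)=(m_{f_*},u_{f_*})$. There are constants $\varepsilon_0,C>0$ such that if $(f,m_0)\in\mathcal X$ and
\[
\varepsilon:=\norm{f-f_*}_{C^N}+\norm{m_0-m_*}_{C^N}\le\varepsilon_0,
\]
then \eqref{dmk} has a unique smooth solution $(\phi m,u)$ on $[0,\infty)$. It satisfies $|\nabla u|\ge1/2$ and
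\begin{equation}\label{stab}
\sup_{t\ge0}\big(\norm{m(t)-m_*}_{C^7}+\norm{u(t)-u_*}_{C^8}\big)\le C\varepsilon.
\end{equation}
Moreover, $f$ is regular, and
\begin{equation}\label{decay}
\sup_{t\ge0}\,(1+t)^n\big(\norm{m(t)-m_f}_{C^k}+\norm{u(t)-u_f}_{C^k}\big)<\infty\quad\text{for all }k,n\in\mathbb N.
\end{equation}
\end{theorem}

The convergence extends to initial densities that are far from equilibrium.

\begin{theorem}\label{basin}
Let $\mathcal B$ be the set of $(f,m_0)\in\mathcal X$ such that $f$ is regular and \eqref{dmk} has a global smooth solution that satisfies \eqref{decay} and has $\nabla u\neq0$ on $[0,\infty)\times\Ob$. Then $\mathcal B$ is open in $\mathcal X$ for the $C^\infty$ topology. It contains $(f,\,m_f\,h(u_f))$ for every regular $f$ and every smooth function $h:\mathbb R\to(0,\infty)$.
\end{theorem}

Our last result concerns the static problem.

\begin{theorem}\label{monge}
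The regular sources form a nonempty $C^N$-open subset of the smooth functions on $\Ob$ with mean zero. If $\rho_0,\rho_1\in C^\infty(\Ob)$ are positive and $\rho_0-\rho_1$ is regular, then the ray-monotone optimal map from $\rho_0$ to $\rho_1$ for the cost $|x-y|$ is a $C^\infty$ diffeomorphism of $\Ob$. In particular, Monge's problem is solved by a smooth diffeomorphism for a nonempty open set of pairs of smooth positive probability densities on $\Ob$.
\end{theorem}

\begin{remark}
We do not settle the conjecture of \cite{FCP} for arbitrary data, nor for sources that are not regular. Our initial densities are positive in $\Omega$ and vanish on $\p\Omega$, as the limit does, whereas the local theory of \cite{FCP} assumes $\min_{\Ob}\mu_0>0$. Vanishing on the boundary is necessary for \eqref{decay}. If $\mu>0$ on $\Ob$, then $\p_\nu u=0$, so $\nabla u(t)$ vanishes at a maximum point of $u(t)$ and cannot converge uniformly to $\nabla u_f$.
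\end{remark}

\begin{remark}
The linearized flow has no exponential rate in general. Let $\Omega=B$, $d\ge3$, $u_*=x_d$ and $\mu_*=\omega$. Then \eqref{lin} linearizes to $\dt w=-e_d\cdot\Pi(we_d)$. For $h=\operatorname{Re}(x_1+ix_2)^n$ one checks that $\Pi(he_d)=\nabla(x_dh)/(n+1)$. Hence $e^{-t/(n+1)}h$ is a solution for every $n$.
\end{remark}

Let us describe the proof of Theorem \ref{main}. The basic energy identity for \eqref{lin} dissipates $X$, not $w$. Since $\Pi(wp)=-\Pi(AX)$, a bound for $X$ controls the derivative of $w$ along $p$, and a Poincar\'e inequality along the rays recovers $w$ with the loss of one derivative. We deal with this loss by the two-tier energy method of Guo and Tice \cite{GT}. A high-order energy stays bounded, a low-order energy decays by interpolation as in \cite{SG}, and each of these facts is used to prove the other. For a damping that acts in one direction only, this method was combined with Poincar\'e's inequality in that direction by Tan and Wang \cite{TW}, who treated non-resistive magnetohydrodynamics in a flat layer. The present problem raises three further difficulties.

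First, the rays are tangent to the boundary and the elliptic operator degenerates there, so derivatives cannot be split into tangential and normal ones. We commute the equations with $\Lambda^s$ instead. This operator is elliptic on the closed manifold $\Sph$ and commutes \emph{exactly} with $\Pi$. The commutation is a weighted analogue of a known property of the Leray projector in an ellipsoid \cite{BR,CV}.

Second, because of the lost derivative, a commutator with one derivative on a coefficient is as large as the dissipation. This is harmless for $p$, which is close to $e_d$, but $b$ is not close to a constant. We show that the leading part of $b^{-1}[\Lambda^s,b]X$ is again a gradient. It can then be used as a test function in \eqref{lin}, which turns it into a lower-order term.

Third, the required smallness of $p-e_d$ depends on $s$, so a fixed chart only gives finite regularity. We therefore prove convergence in one norm first. We then change to charts that almost straighten the limit, and find that all higher norms are bounded without any further smallness assumption.

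\medskip
\noindent{\bf Notation.}
Repeated indices are summed, $\norm\cdot_\infty$ is the supremum norm, and $C^k$ norms are taken on $\Bb$ or $\Ob$. In Sections \ref{sec3} and \ref{sec4} two kinds of constants must be kept apart. A constant $C_K$ depends only on $d$, $s$ and the number $K$ in \eqref{H1}. A constant $C$, or one implied by $\ls$, may also depend on the chart, on $a$, on the number $K'$ in \eqref{H2}, and on an upper bound for $\norm F_s$. No constant depends on the length of the time interval.

\section{A priori estimates}\label{sec3}

Throughout this section $s\ge r$ is an even integer. The properties of $\HH^s$ and $\Pi$ that we use are collected in Appendix \ref{appA}.

\subsection{Local solutions}

\begin{lemma}\label{local}
Fix a chart. In \eqref{sys}, $U\in\HH^s$ is a smooth function of $(\sigma,F)\in\HH^s\times(\HH^s\cap\RR)$. So is $\theta\in\HH^s$ on the open set where $U\ne0$ on $\Bb$, and there
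\begin{equation}\label{tame}
\norm U_s+\norm\theta_s\le C(1+\norm\sigma_s),
\end{equation}
where $C$ depends only on $s$, the chart, upper bounds for $\norm F_s$ and $\norm\sigma_r$, and a lower bound for $|U|$.

For smooth data with $U(0)\ne0$ on $\Bb$, the system \eqref{sys} has a unique local smooth solution. It can be continued as long as $\norm\sigma_r$ and $\norm{1/|U|}_\infty$ stay bounded. On compact time intervals it depends continuously on $(\sigma(0),F)$ in $\HH^s$.
\end{lemma}

\begin{proof}
By Lemma \ref{elliptic}, the operator $\Pi A$ is invertible on $\HH^s\cap\RR$. It depends smoothly on $\sigma$, because $\HH^s$ is an algebra on which smooth functions act smoothly. The bound \eqref{tame} follows from \eqref{ell} and \eqref{moser}. Thus \eqref{sys} is an ordinary differential equation in $\HH^s$ with a smooth vector field. Since \eqref{tame} is linear in $\norm\sigma_s$, Gronwall's lemma gives the continuation criterion and shows that the maximal existence time does not depend on $s$.
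\end{proof}

For the rest of the section we consider a smooth solution on a time interval on which
\begin{equation}\label{H1}
A\ge K^{-1}I,\qquad b\ge K^{-1},\qquad\norm A_{C^1}+\norm b_{C^3}\le K,\qquad\norm{p-e_d}_{C^2}\le\delta,
\end{equation}
and
\begin{equation}\label{H2}
\norm\sigma_r\le K',\qquad\theta\ge-\tfrac12.
\end{equation}
The number $\delta\in(0,1)$ will be chosen small \emph{in terms of $d$, $s$ and $K$ only}. We write
\[
q=p-e_d,\qquad\ell=\norm w_r,\qquad\Gamma=1+\norm\sigma_s,
\]
and define the two energies
\[
\EE_0=\ip{b^{-1}w}{w}\simeq\norm w_0^2,\qquad\EE_s=\ip{b^{-1}\Lambda^sw}{\Lambda^sw}\simeq\norm w_s^2.
\]

\begin{lemma}\label{basic}
We have
\begin{gather}
\norm A_s+\norm b_s+\norm p_s+\norm w_s\ls\Gamma,\label{b1}\\
\norm w_{C^1}+\norm X_{C^1}+\norm{\dt b}_\infty\ls\ell,\label{b2}\\
\norm X_s\ls\norm w_s+\Gamma\ell,\qquad\norm{AX}_s\le C_K\norm X_s+C\Gamma\ell.\label{b3}
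\end{gather}
\end{lemma}

\begin{proof}
The estimate \eqref{b1} follows from \eqref{wpb}, \eqref{tame} and \eqref{moser}. With $r$ in place of $s$ it gives $\norm A_r+\norm p_r\ls1$. Applying Lemma \ref{elliptic} to \eqref{lin}, we get $\norm X_r\ls\norm{wp}_r\ls\ell$ and $\norm X_s\ls\norm{wp}_s+\Gamma\ell$. Moreover,
\[
\dt b=-b\Big(\theta+\frac{\dt\theta}{1+\theta}\Big),\qquad\dt\theta=\frac{b\,p\cdot X}{a}.
\]
Now \eqref{b2} and \eqref{b3} follow from \eqref{embed} and \eqref{prod}.
\end{proof}

\subsection{Dissipation of $w$}

We begin with a Poincar\'e inequality along the integral curves of $p$. It holds uniformly up to the points where these curves touch the boundary.

\begin{lemma}\label{poincare}
There are $\delta_0,C_0>0$, depending only on $d$, such that if $p$ is smooth and $\norm{p-e_d}_{C^2}\le\delta_0$, then
\begin{equation}\label{poin}
\norm h_0\le C_0\norm{\Pi(hp)}_1\quad\text{for all }h\in C^\infty(\Bb).
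\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=-\frac12\diverge(\omega p)$. For $p=e_d$ this is $x_d$, so $p\cdot\nabla\zeta\ge\frac12$ if $\delta_0$ is small. Integrating by parts twice,
\[
-\int_B\zeta h\diverge(\omega hp)=\int_B\omega h\,p\cdot\nabla(\zeta h)=\frac12\int_B\omega h^2\,p\cdot\nabla\zeta+\int_B\zeta^2h^2.
\]
The left side is at most $\int_B\zeta^2h^2+\frac14\int_B|\diverge(\omega hp)|^2$. Hence $\norm h_0^2\le\int_B|\diverge(\omega hp)|^2$. The field $Y=\Pi(hp)$ is smooth, and $\diverge(\omega hp)=\diverge(\omega Y)$ because $hp-Y$ is orthogonal to all gradients. Finally, by \eqref{hardy},
\[
\int_B|\diverge(\omega Y)|^2\le C(d)\int_B\big(|Y|^2+\omega^2|\nabla Y|^2\big)\le C_0^2\norm Y_1^2.\qedhere
\]
\end{proof}

We assume $\delta\le\delta_0$ from now on.

\begin{prop}\label{recover}
If $\delta$ is small in terms of $d$ and $s$, then
\begin{equation}\label{rec}
\norm w_{s-1}\le C_K\norm X_s+C\Gamma\ell.
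\end{equation}
\end{prop}

\begin{proof}
Apply \eqref{poin} to $h=\Lambda^{s-1}w$. Since $\Pi$ commutes with $\Lambda$ and $\Pi(wp)=-\Pi(AX)$,
\[
\norm w_{s-1}\le C_0\norm{AX}_s+C_0\norm{[\Lambda^{s-1},q]w}_1.
\]
We have $\Lambda[\Lambda^{s-1},q]w=[\Lambda^s,q]w-[\Lambda,q]\Lambda^{s-1}w$. By \eqref{comm} and Lemma \ref{basic}, the $\HH^0$ norm of this expression is at most $C(d,s)\delta\norm w_{s-1}+C\Gamma\ell$. We absorb the first term on the left and use \eqref{b3}.
\end{proof}

\subsection{Energy evolution}

\subsubsection{The high-order energy}

The next lemma treats the commutator with $b$. The first term on the right side of \eqref{bcomm} has a small coefficient, and the second is of lower order.

\begin{lemma}\label{blemma}
We have
\begin{equation}\label{bcomm}
\big|\ip{b^{-1}\Lambda^sw}{[\Lambda^s,b]X_d}\big|\le C_K\delta\norm w_{s-1}\norm X_s+C_K\norm X_{s-1}\big(\norm X_s+\norm w_{s-1}\big)+C\Gamma\ell\big(\norm w_s+\norm X_s\big).
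\end{equation}
\end{lemma}

\begin{proof}
Consider the first-order operator $Lh=-s\,b^{-1}\nabla_\Sph b\cdot\nabla_\Sph h$. As a vector field on $\Sph$ it satisfies $\norm{Lh}_i\le C_K\norm h_{i+1}$ for $i=0,1$. On $\Bb$ it reads
\[
L=L_k\p_k,\qquad L_k=-s\,b^{-1}(\p_kb-x_k\,x\cdot\nabla b),\qquad\norm{L_k}_{C^2}\le C_K.
\]
Since $\Lambda^{s-2}X\in\RR$, we can write $\Lambda^{s-2}X=\nabla\psi$ with $\psi$ smooth. Put $V=\nabla(L\psi)\in\RR$. Then
\[
V_j=L\Lambda^{s-2}X_j+(\p_jL_k)\Lambda^{s-2}X_k,
\]
and consequently
\begin{equation}\label{V}
\norm V_0\le C_K\norm X_{s-1},\qquad\norm V_1\le C_K\norm X_s,\qquad\norm{V_d-L\Lambda^{s-2}X_d}_1\le C_K\norm X_{s-1}.
\end{equation}
By Lemma \ref{expand}, Lemma \ref{basic} and the last bound in \eqref{V},
\[
b^{-1}[\Lambda^s,b]X_d=V_d+R_0+R_1,\qquad\norm{R_0}_0\le C\Gamma\ell,\qquad\norm{R_1}_1\le C_K\norm X_{s-1}+C\Gamma\ell,
\]
where $R_0=b^{-1}(\Lambda^sb)X_d$. The two remainders contribute at most $\norm w_s\norm{R_0}_0+\norm w_{s-1}\norm{R_1}_1$, which is bounded by the right side of \eqref{bcomm}.

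For the main term we write $we_d=wp-wq$ and test \eqref{lin} with $\Lambda^sV\in\RR$:
\[
\ip{\Lambda^sw}{V_d}=\ip{\Lambda^s(wp)}{V}-\ip{\Lambda^s(wq)}{V}=-\ip{\Lambda^s(AX)}{V}-\ip{\Lambda^{s-1}(wq)}{\Lambda V}.
\]
By \eqref{prod}, $\norm{wq}_{s-1}\le C_K\delta\norm w_{s-1}+C\Gamma\ell$. Together with \eqref{b3} and \eqref{V}, this proves \eqref{bcomm}.
\end{proof}

\begin{prop}\label{high}
There is $\delta=\delta(d,s,K)>0$ such that \eqref{H1} and \eqref{H2} imply
\begin{equation}\label{highest}
\frac d{dt}\EE_s+\frac1K\norm X_s^2\ls\Gamma\ell\,\big(\norm w_s+\Gamma\ell\big).
\end{equation}
\end{prop}

\begin{proof}
Write $W=\Lambda^sw$ and $Z=\Lambda^sX\in\RR$. The first equation of \eqref{lin} gives
\[
\frac12\frac d{dt}\EE_s=\ip{Wp}{Z}+\ip{b^{-1}W}{[\Lambda^s,bp_j]X_j}-\frac12\ip{b^{-2}\dt b\,W}{W}.
\]
The second equation, tested with $\Lambda^sZ$, gives
\[
\ip{Wp}{Z}=-\ip{AZ}{Z}-\ip{[\Lambda^s,A]X+[\Lambda^s,q]w}{Z}.
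\]
Splitting $bp=be_d+bq$, we obtain
\begin{equation}\label{ident}
\frac12\frac d{dt}\EE_s+\ip{AZ}{Z}=I_1+I_2+I_3+\ip{b^{-1}W}{[\Lambda^s,b]X_d},
\end{equation}
where
\[
I_1=-\tfrac12\ip{b^{-2}\dt b\,W}{W},\qquad I_2=-\ip{[\Lambda^s,A]X+[\Lambda^s,q]w}{Z},\qquad I_3=\ip{b^{-1}W}{[\Lambda^s,bq_j]X_j}.
\]

By Lemma \ref{basic}, $|I_1|\ls\ell\norm w_s^2\ls\Gamma\ell\norm w_s$. By \eqref{comm},
\[
|I_2|\le\big(C_K\norm X_{s-1}+C_K\delta\norm w_{s-1}+C\Gamma\ell\big)\norm X_s.
\]
For $I_3$ we apply Lemma \ref{expand} with $g=bq_j$, noting that $\norm{bq}_{C^2}\le C_K\delta$. It shows that $b^{-1}[\Lambda^s,bq_j]X_j$ is the sum of $b^{-1}\Lambda^s(bq_j)X_j$, whose $\HH^0$ norm is at most $C\Gamma\ell$, and a function whose $\HH^1$ norm is at most $C_K\delta\norm X_s+C\Gamma\ell$. Hence
\[
|I_3|\le C_K\delta\norm w_{s-1}\norm X_s+C\Gamma\ell\norm w_s.
\]

We insert these bounds and \eqref{bcomm} in \eqref{ident}, and estimate $\norm w_{s-1}$ by \eqref{rec}. The result is
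\[
\frac12\frac d{dt}\EE_s+\frac1K\norm X_s^2\le C_K\delta\norm X_s^2+C_K\norm X_{s-1}\norm X_s+C\Gamma\ell\big(\norm w_s+\norm X_s\big).
\]
Choose $\delta$ so that $C_K\delta\le1/(4K)$. By interpolation and \eqref{b2}, the second term on the right is at most $\norm X_s^2/(4K)+C\ell^2$. The last term is bounded by means of \eqref{b3}, and \eqref{highest} follows.
\end{proof}

\subsubsection{The low-order energy}

\begin{prop}\label{low}
Assume that \eqref{H1} and \eqref{H2} hold on $[t_0,T]$, that $\int_{t_0}^T\ell\,dt\le K'$, and that $\norm w_s+\Gamma\ell\le M$ on $[t_0,T]$. Then on this interval
\begin{equation}\label{lowest}
\norm{w(t)}_0\ls\min\big\{\norm{w(t_0)}_0,\ M(1+t-t_0)^{-(s-1)/2}\big\}.
\end{equation}
\end{prop}

\begin{proof}
From \eqref{lin} and \eqref{b2},
\[
\frac d{dt}\EE_0+2\ip{AX}{X}=-\ip{b^{-2}\dt b\,w}{w}\le C\ell\,\EE_0.
\]
By \eqref{poin}, interpolation and \eqref{b3},
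\[
\norm w_0\le C_0\norm{AX}_1\ls\norm X_1\le\norm X_0^{1-1/s}\norm X_s^{1/s}\ls\norm X_0^{1-1/s}M^{1/s}.
\]
The function $E(t)=\EE_0(t)\exp\big(-C\int_{t_0}^t\ell\big)$ is comparable to $\norm w_0^2$. We conclude that, for some $c>0$,
\[
E'+c\,M^{-2/(s-1)}E^{s/(s-1)}\le0.
\]
Thus $E$ is nonincreasing and $E(t)\ls M^2(t-t_0)^{-(s-1)}$. For $t-t_0\le1$ we use $\norm w_0\le M$ instead.
\end{proof}

\subsection{Global energy estimates}

We now work in the setting of Theorem \ref{main}, with $s=N$. By Lemma \ref{straight} we can take a chart that straightens $u_*$, and we choose $a$ so that $p=e_d$ at the steady state $(\sigma_*,F_*)$. Lemmas \ref{proj} and \ref{local} give, for small $\varepsilon$,
\begin{equation}\label{init}
\norm{\sigma(0)-\sigma_*}_N+\norm{F-F_*}_N+\norm{w(0)}_N\ls\varepsilon.
\end{equation}
In particular, $U(0)$ does not vanish. Define
\[
\mathcal G(T)=\sup_{0\le t\le T}\big(\norm{w(t)}_N+(1+t)^3\norm{w(t)}_r\big).
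\]

\begin{theorem}\label{apriori}
There are $\eta,C>0$, determined by $f_*$ and $\Omega$, such that if $\varepsilon\le\eta$ and $\mathcal G(T)\le\eta$, then $\mathcal G(T)\le C\varepsilon$.
\end{theorem}

\begin{proof}
Write $M=\mathcal G(T)$. Since $\dt\sigma=w/a$, on $[0,T]$ we have
\begin{equation}\label{sig}
\norm{\sigma-\sigma_*}_r\ls\varepsilon+M,\qquad\Gamma\ls1+t.
\end{equation}
Near $(\sigma_*,F_*)$, the quantities $A,b,p,\theta\in\HH^r$ depend continuously on $(\sigma,F)\in\HH^r\times\HH^r$. We may therefore fix $K$ and $K'$ according to the steady state, and then take $\eta$ so small that \eqref{H1} and \eqref{H2} hold with $\delta=\delta(d,N,K)$.

We have $\int_0^T\ell\le\eta$ and $\norm w_N+\Gamma\ell\ls M$. Proposition \ref{low} and \eqref{init} yield
\[
\norm w_0\ls\min\big\{\varepsilon,\ M(1+t)^{-(N-1)/2}\big\}.
\]
Let $\vartheta=8/N$, so that $1-r/N=2\vartheta$ and $\vartheta(N-1)/2\ge3$. We interpolate and use each of the last two bounds to the power $\vartheta$:
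\begin{equation}\label{ellgain}
\ell\le\norm w_0^{2\vartheta}\norm w_N^{1-2\vartheta}\ls\varepsilon^\vartheta M^{1-\vartheta}(1+t)^{-3}.
\end{equation}
Integrating \eqref{highest} in time, with the help of \eqref{sig} and \eqref{ellgain}, we find
\[
\norm{w(t)}_N^2\ls\varepsilon^2+M\int_0^t\Gamma\ell\ls\varepsilon^2+\varepsilon^\vartheta M^{2-\vartheta}.
\]
Together with \eqref{ellgain}, this gives
\[
M^2\ls\varepsilon^2+\varepsilon^\vartheta M^{2-\vartheta}+\varepsilon^{2\vartheta}M^{2-2\vartheta}.
\]
Young's inequality then shows that $M\ls\varepsilon$.
\end{proof}

By \eqref{init}, $\mathcal G(0)\ls\varepsilon$. If $\varepsilon_0$ is small enough, Theorem \ref{apriori}, Lemma \ref{local} and a continuity argument show that the smooth solution is global, with $\theta\ge-1/2$ and $\mathcal G(\infty)\ls\varepsilon$. In particular,
\begin{equation}\label{first}
\norm{\theta(t)}_r\ls\varepsilon(1+t)^{-3},\qquad\sup_{t\ge0}\norm{\sigma(t)-\sigma_*}_r\ls\varepsilon.
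\end{equation}
This proves \eqref{stab}, because $U$ is a smooth function of $(\sigma,F)$ and $\HH^r\subset C^7$. Moreover, $\sigma(t)$ and $U(t)$ converge in $\HH^r$ as $t\to\infty$. Hence
\begin{equation}\label{limit}
m(t)\to m_\infty>0\ \text{ in }C^7(\Ob),\qquad u(t)\to u_\infty\ \text{ in }C^8(\Ob),\qquad|\nabla u_\infty|=1.
\end{equation}

\section{Smooth convergence}\label{sec4}

\subsection{Estimates of all orders}

We continue with the global solution just constructed. By Appendix \ref{appA}, a change of chart replaces the $\HH^s$ norms by equivalent ones. It replaces $\theta$ by its pullback, and $\sigma$ by its pullback plus a fixed smooth function. Hence in every chart $\norm\sigma_r$ is bounded and $\norm\theta_r\le C(1+t)^{-3}$.

\begin{prop}\label{all}
For every even $s\ge r$,
\[
\sup_{t\ge0}\big(\norm{\theta(t)}_s+(1+t)^{(s-1)/2}\norm{\theta(t)}_0\big)<\infty.
\]
\end{prop}

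\begin{proof}
{\bf Choice of a new chart.}
By \eqref{limit} and Lemma \ref{straight} with $k=7$, there is a $C^4$ diffeomorphism $\Phi_\infty:\Bb\to\Ob$ that straightens $u_\infty$. Define $\sigma_\infty,A_\infty,U_\infty$ from $(m_\infty,u_\infty)$ and $\Phi_\infty$ by \eqref{unknowns}. They belong to $C^3(\Bb)$, and $A_\infty U_\infty=a_\infty e_d$ with $a_\infty\in C^3(\Bb)$ positive. Choose smooth diffeomorphisms $\Phi_j:\Bb\to\Ob$ converging to $\Phi_\infty$ in $C^4$ \cite[Chapter 2]{H}, and smooth positive functions $a_j$ converging to $a_\infty$ in $C^3$.

Division by $\omega$ maps $C^4$ functions that vanish on $\p B$ continuously into $C^3$. Therefore the coefficients computed from $(m(t),u(t))$ with $\Phi_j$ and $a_j$ satisfy
\[
A\to A_\infty,\qquad b\to a_\infty^2e^{-\sigma_\infty},\qquad p\to e_d\qquad\text{in }C^3(\Bb)\text{ as }\min\{j,t\}\to\infty.
\]
So the first three conditions in \eqref{H1} hold for all large $j$ and $t$, with a constant $K$ \emph{independent of $j$}. This determines $\delta(d,s,K)$. We now fix $j$ and $t_0$ so large that the last condition in \eqref{H1} also holds for all $t\ge t_0$. In this chart \eqref{H2} holds for some $K'$, and $\ell\ls(1+t)^{-3}$.

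\smallskip
{\bf Estimates in the new chart.}
Let $M(t)=1+\sup_{t_0\le\tau\le t}\norm{w(\tau)}_s$. As $\sigma(t_0)$ is smooth and $\dt\sigma=w/a_j$, we have $\Gamma\ls(1+t)M(t)$, with constants that now depend on the solution. Thus $\Gamma\ell\ls(1+t)^{-2}M(t)$, and Proposition \ref{high} gives
\[
M(t)^2\ls1+\int_{t_0}^t(1+\tau)^{-2}M(\tau)^2\,d\tau.
\]
By Gronwall's lemma $M$ is bounded, and so is $\Gamma\ell$. The decay of $\norm w_0$ now follows from Proposition \ref{low}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Existence, the bound $|\nabla u|\ge1/2$ and \eqref{stab} were proved at the end of Section \ref{sec3}. Uniqueness follows from Lemma \ref{local}.

Fix a chart. By Proposition \ref{all} and interpolation, every norm $\norm{\theta(t)}_s$ decays faster than any power of $t$. The same is then true of $\sigma(t)-\sigma(\infty)=-\int_t^\infty\theta$ and, by Lemma \ref{local}, of $U(t)-U(\infty)$. In view of \eqref{embed}, $m_\infty$ and $u_\infty$ are smooth, and the convergence in \eqref{limit} holds in every $C^k$ norm, faster than any power of $t$. Letting $t\to\infty$ in \eqref{weak} gives $f=-\diverge(\phi m_\infty\nabla u_\infty)$. Hence $f$ is regular, $(m_f,u_f)=(m_\infty,u_\infty)$, and \eqref{decay} holds.
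\end{proof}

\begin{proof}[Proof of Theorem \ref{basin}]
Let $(f,m_0)\in\mathcal B$, and let $\varepsilon_0$ be given by Theorem \ref{main} for $f_*=f$. Choose $T$ with $\norm{m(T)-m_f}_{C^N}<\varepsilon_0/2$, and an even $s$ with $\HH^s\subset C^N$. By Lemma \ref{local}, all data close enough to $(f,m_0)$ in $C^s$ give smooth solutions on $[0,T]$ with nonvanishing gradient, which satisfy the hypothesis of Theorem \ref{main} at time $T$. So $\mathcal B$ is open.

If $m_0=m_f\,h(u_f)$, put $h_t=1+e^{-t}(h-1)>0$ and let $H_t$ be a primitive of $1/h_t$. Take $m=m_f\,h_t(u_f)$ and $u=H_t(u_f)$, with the constant in $H_t$ fixed by $\int_\Omega u=0$. Then $m\nabla u=m_f\nabla u_f$ and
\[
\dt m=m_f\big(1-h_t(u_f)\big)=m(|\nabla u|-1).
\]
This is a global smooth solution with $\nabla u\neq0$, and it converges exponentially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{monge}]
Openness follows from Theorem \ref{main} with $m_0=m_*$.

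Let $f=\rho_0-\rho_1$ be regular. Take a chart that straightens $u_f$, so that $AU=ae_d$ with $a$ smooth and positive. Put $\tilde\rho_i=(\rho_i\circ\Phi)J$, and extend $\tilde\rho_1$ to a smooth positive function near $\Bb$. The first equation of \eqref{mk} reads $\p_d(\omega a)=\tilde\rho_1-\tilde\rho_0$. Hence $\tilde\rho_0$ and $\tilde\rho_1$ have the same mass on each vertical chord $\{x'\}\times[z_-,z_+]$. The increasing rearrangement $Z(x)\in[z_-,z_+]$ is characterized by either of the equivalent relations
\[
\int_{z_-}^{Z}\tilde\rho_1(x',z)\,dz=\int_{z_-}^{x_d}\tilde\rho_0(x',z)\,dz,\qquad\int_Z^{x_d}\tilde\rho_1(x',z)\,dz=\omega(x)a(x).
\]
The second relation shows that $Z\le x_d$ and, by the implicit function theorem, that $Z\in C^\infty(\Bb)$. The first gives $\p_dZ=\tilde\rho_0(x)/\tilde\rho_1(x',Z)>0$. So $x\mapsto(x',Z(x))$ is a smooth diffeomorphism of $\Bb$ that pushes $\tilde\rho_0$ to $\tilde\rho_1$.

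Its conjugate $T$ by $\Phi$ pushes $\rho_0$ to $\rho_1$, is increasing on each ray, and satisfies
\[
|x-T(x)|=u_f(x)-u_f(T(x)).
\]
As $u_f$ is $1$-Lipschitz on the convex set $\Ob$, every transport from $\rho_0$ to $\rho_1$ costs at least $\int_\Omega fu_f$, and $T$ attains this value.

Finally, positive multiples of regular sources are regular. For any smooth positive probability density $\rho_1$, we may therefore take $\rho_0=\rho_1+f$ with $f$ regular and small. This shows that the open set of pairs is nonempty.
\end{proof}

\appendix

\section{Weighted spaces and elliptic regularity}\label{appA}

Let $\mathcal V_n$ be the space of polynomials of degree at most $n$ that are orthogonal in $L^2(B,\omega\,dx)$ to all polynomials of degree less than $n$. Let $\mathcal U_n$ be the analogous space for $L^2(B,dx)$. The operator \eqref{Lambda} is symmetric and does not raise degrees, so it acts on $\mathcal V_n$ as multiplication by $1+n(n+d+2)$. Thus $\mathcal V_n$ consists of the spherical harmonics of degree $n$ on $\Sph$ that depend only on $x$. The space $\mathcal U_n$ has the same description on the unit sphere of $\mathbb R^d\times\mathbb R^2$; see \cite{DX}.

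For $h\in\mathcal V_n$ we have the standard bound $\norm h_\infty\le C(1+n)^{(d+2)/2}\norm h_0$ for spherical harmonics. A polynomial $h$ of degree $n$ satisfies Markov's inequality $\norm{\nabla h}_\infty\le n^2\norm h_\infty$ on the ball \cite{K}. Summing over $n$ gives the second of the embeddings
\begin{equation}\label{embed}
C^s(\Bb)\subset\HH^s\quad(s\in\mathbb N),\qquad\HH^s\subset C^k(\Bb)\quad\Big(s>2k+\frac{d+3}2\Big),
\end{equation}
and the first is clear. A smooth diffeomorphism $\Xi$ of $\Bb$ lifts to the smooth diffeomorphism
\[
(x,y)\mapsto\big(\Xi(x),\ (\omega(\Xi(x))/\omega(x))^{1/2}\,y\big)
\]
of $\Sph$. Hence composition with $\Xi$ is an isomorphism of each $\HH^s$.

We have $\nabla_\Sph g\cdot\nabla_\Sph h=\nabla g\cdot\nabla h-(x\cdot\nabla g)(x\cdot\nabla h)$, so $\omega|\nabla h|^2\le|\nabla_\Sph h|^2\le|\nabla h|^2$. Multiply the identity $\diverge(\omega x)=(d+2)\omega-2$ by $h^2$ and integrate by parts. This gives the Hardy inequality
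\begin{equation}\label{hardy}
\int_B\big(h^2+\omega^2|\nabla h|^2\big)\le(d+2)\int_B\omega h^2+2\int_B\omega^2|\nabla h|^2\le C(d)\norm h_1^2.
\end{equation}
Combining it with Poincar\'e's inequality on $\Sph$, we get
\begin{equation}\label{wpoin}
\inf_{c\in\mathbb R}\norm{h-c}_{L^2(B)}\le C(d)\norm{\nabla h}_0.
\end{equation}

We use the standard product, composition and commutator estimates on the closed manifold $\Sph$; see \cite[Chapter 3]{T}. For $s\ge0$ and a smooth function $\Theta$,
\begin{gather}
\norm{gh}_s\le C\big(\norm g_\infty\norm h_s+\norm g_s\norm h_\infty\big),\label{prod}\\
\norm{\Theta(\cdot,h)}_s\le C(\Theta,\norm h_\infty)\,(1+\norm h_s).\label{moser}
\end{gather}
For even $s\ge2$,
\begin{equation}\label{comm}
\norm{[\Lambda,g]h}_0\le C\norm g_{C^1}\norm h_0,\qquad\norm{[\Lambda^s,g]h}_0\le C\big(\norm g_{C^1}\norm h_{s-1}+\norm g_s\norm h_\infty\big).
\end{equation}
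The constants in \eqref{prod} and \eqref{comm} depend only on $d$ and $s$.

\begin{lemma}\label{expand}
For even $s\ge4$,
\[
[\Lambda^s,g]h=-s\,\nabla_\Sph g\cdot\nabla_\Sph\Lambda^{s-2}h+(\Lambda^sg)h+R,\qquad\norm R_1\le C(d,s)\big(\norm g_{C^2}\norm h_{s-1}+\norm g_s\norm h_{C^1}\big).
\]
\end{lemma}

\begin{proof}
Iterate the identity $[\Lambda^2,g]h=-2\nabla_\Sph g\cdot\nabla_\Sph h-(\Delta_\Sph g)h$. Then $R$ is a sum of contractions of $\nabla_\Sph^ig\otimes\nabla_\Sph^jh$, with smooth coefficients, in which $i+j\le s$, $i\le s-1$ and $j\le s-2$. After at most one more derivative we have $i+j\le s+1$, $i\le s$ and $j\le s-1$. We use the Gagliardo--Nirenberg estimate
\[
\norm{\nabla_\Sph^kP\otimes\nabla_\Sph^lQ}_0\le C\big(\norm P_\infty\norm Q_{k+l}+\norm P_{k+l}\norm Q_\infty\big).
\]
If $i+j=s+1$, then $i\ge2$ and $j\ge1$, and we take $P=\nabla_\Sph^2g$ and $Q=\nabla_\Sph h$. If $i+j\le s$ and $i\ge1$, we take $P=\nabla_\Sph g$ and $Q=h$. The terms with $i=0$ are bounded directly.
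\end{proof}

\begin{lemma}\label{proj}
The projection $\Pi$ commutes with all powers of $\Lambda$, and the smooth elements of $\RR$ are exactly the gradients of smooth functions. If $g\in C^\infty(\Bb)$ has mean zero, there is a unique $F\in\RR$ with $\ip{F}{\nabla\psi}=\int_Bg\psi$ for all smooth $\psi$. It satisfies $\norm F_s\le C(d,s)\norm g_{C^s}$ for $s\in\mathbb N$.
\end{lemma}

\begin{proof}
Let $\psi\in\mathcal U_{n+1}$, and let $h$ be a polynomial of degree less than $n$. Then $\p_j(\omega h)$ has degree at most $n$, so
\[
\ip{\p_j\psi}{h}=-\int_B\psi\,\p_j(\omega h)=0.
\]
Thus $\nabla\mathcal U_{n+1}\subset(\mathcal V_n)^d$. Polynomials are dense in $C^1(\Bb)$, so $\RR$ is the closed orthogonal sum of the spaces $\nabla\mathcal U_{n+1}$. Each of them lies in an eigenspace of $\Lambda$, which proves the commutation. Elements of $\RR$ are curl-free, so the smooth ones are gradients.

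The field $F$ exists by \eqref{wpoin} and the Riesz theorem. Let $F_n=\nabla\psi$, with $\psi\in\mathcal U_{n+1}$, be its component in $(\mathcal V_n)^d$, and let $g_{n+1}$ be the component of $g$ in $\mathcal U_{n+1}$. By \eqref{wpoin},
\[
\norm{F_n}_0^2=\int_Bg_{n+1}\psi\le C(d)\norm{g_{n+1}}_{L^2(B)}\norm{F_n}_0.
\]
Hence $\norm F_s$ is bounded by the $H^s$ norm of $g$ on the sphere of $\mathbb R^d\times\mathbb R^2$, and so by $\norm g_{C^s}$.
\end{proof}

\begin{lemma}\label{elliptic}
Let $s\ge r$ be even, and let $A\in\HH^s$ be a symmetric matrix field with $A\ge\kappa^{-1}I$ and $\norm A_r\le\kappa$. For each $Y\in\HH^s$ there is a unique $X\in\RR$ with $\Pi(AX)=\Pi Y$, and
\begin{equation}\label{ell}
\norm X_r\le C\norm Y_r,\qquad\norm X_s\le C\big(\norm Y_s+\norm A_s\norm Y_r\big),\qquad C=C(d,s,\kappa).
\end{equation}
\end{lemma}

\begin{proof}
The Lax--Milgram theorem gives a unique $X\in\RR$, with $\norm X_0\le\kappa\norm Y_0$. It suffices to prove \eqref{ell} for the Galerkin approximations in the spaces $\bigoplus_{j\le n}\nabla\mathcal U_{j+1}$, which are invariant under $\Lambda$. Testing with $\Lambda^{2s}X$ and using \eqref{comm}, we obtain
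\[
\kappa^{-1}\norm X_s\le\norm Y_s+\norm{[\Lambda^s,A]X}_0\le\norm Y_s+C\big(\norm X_{s-1}+\norm A_s\norm X_\infty\big).
\]
For $s=r$ we use $\norm X_\infty\le C\norm X_{r-1}$ and interpolate between $\HH^0$ and $\HH^r$. This gives the first estimate. The second follows by interpolating $\norm X_{s-1}$ and using $\norm X_\infty\le C\norm Y_r$.
\end{proof}

\section{Straightening the rays}\label{appB}

\begin{proof}[Proof of Lemma \ref{straight}]
Let $e=\nabla u$ and $\zeta=e\cdot\nabla\phi$, and extend $e$ and $\phi$ to a neighborhood of $\Ob$ with the same regularity. On $\Ob$ we have $(e\cdot\nabla)e=0$, and so
\[
e\cdot\nabla\zeta=\nabla^2\phi(e,e)<0.
\]
The maximal integral curves of $e$ in $\Ob$ are therefore chords, on which $\phi$ is strictly concave and vanishes at both ends. A chord reduces to a point exactly when it lies in $\p\Omega\cap\{\zeta=0\}$. Hence each chord meets the set $\Sigma=\Ob\cap\{\zeta=0\}$ exactly once.

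The set $\Sigma$ is a compact $C^k$ hypersurface transversal to $e$. It is also transversal to $\p\Omega$, because $e\cdot\nabla\phi=0\neq e\cdot\nabla\zeta$ and $\nabla\phi\ne0$ on $\Sigma\cap\p\Omega$. Using the flow of $e$, we can write each $x\in\Ob$ uniquely as
\[
x=\pi(x)+\tau(x)e(x),\qquad\pi(x)\in\Sigma,
\]
with $\pi(x)$ on the chord through $x$. The maps $\pi$ and $\tau$ are $C^k$, and $\pi$ is a submersion whose differential has kernel $\mathbb Re$.

Let $\rho=\phi|_\Sigma$, so that $\p\Sigma=\{\rho=0\}$. At a critical point of $\rho$, the vector $\nabla\phi$ is orthogonal to both $T\Sigma$ and $e$, and hence vanishes. So the only critical point of $\rho$ is the maximum point $x_0$ of $\phi$, and it is nondegenerate. Morse's lemma gives $C^{k-2}$ coordinates $y$ near $x_0$ in which $\rho=1-|y|^2$. By a partition of unity, choose a $C^{k-3}$ vector field $V$ on $\Sigma$ that equals $y\cdot\p_y$ near $x_0$ and satisfies $V(1-\rho)=2(1-\rho)$ everywhere. Extend $y$ along the flow of $V$ by the rule $Vy=y$. This gives a $C^{k-3}$ diffeomorphism $y$ from $\Sigma$ onto the closed unit ball of $\mathbb R^{d-1}$, with $\rho=1-|y|^2$.

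Taylor's formula along the chords gives $\phi=\rho\circ\pi-\tau^2h$, where
\[
h=-\int_0^1(1-t)\,\nabla^2\phi(\pi+t\tau e)(e,e)\,dt
\]
is positive and of class $C^k$. Put $z=\tau\sqrt h$ and $\Psi=(y\circ\pi,z)$. Then $|\Psi|^2=1-\phi$. We claim that $e\cdot\nabla z>0$. On $\Sigma$ this derivative equals $\sqrt h$. Off $\Sigma$ we have $2z\,e\cdot\nabla z=-\zeta$, and $z$ and $\zeta$ have opposite signs. Consequently $\Psi$ has an invertible differential and maps each chord bijectively onto the corresponding vertical chord of $\Bb$. Its inverse is the required diffeomorphism $\Phi$.
\end{proof}

\end{document}
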